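\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{lemma_positivity}{Lemma~\ref{positivity}}
\newtheorem*{lemma_representation}{Lemma~\ref{representation}}
\newtheorem*{thm_complement}{Theorem~\ref{complement}}
\newtheorem*{thm_P}{Theorem~\ref{propertyP}}
\newtheorem*{thm_magnus}{Theorem~\ref{magnus}}
\numberwithin{equation}{section}

\newcommand{\nc}[1]{\langle\!\langle #1 \rangle\!\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
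\newcommand{\R}{\mathbb{R}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\ii}{\mathbf{i}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Property P for null-homotopic knots]{Dehn filling and the knot group:\\ Property P for null-homotopic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a null-homotopic knot in a closed oriented $3$--manifold $Y$.
The fundamental group of each Dehn surgery on $K$ maps onto $\pi_1(Y)$.
For $Y=S^3$, Property P says that this map has a kernel unless the knot or the surgery is trivial.
We ask what remains true in other $3$--manifolds.
We prove that a non-trivial surgery on a non-trivial null-homotopic knot never gives back the oriented manifold $Y$.
Hence null-homotopic knots are determined by their oriented complements in every closed oriented $3$--manifold, which answers a question of Boileau.
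If $Y$ has no lens space summand, then the surgery changes even the fundamental group.
As an application, distinct slopes on an irreducible $3$--manifold with incompressible torus boundary have distinct normal closures, unless the filled manifolds are spherical or have a lens space summand.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{Introduction}

\subsection{Background}
\label{background}

All $3$--manifolds in this article are compact, connected and oriented.
Lens spaces do not include $S^3$ or $S^1\times S^2$.

Let $M$ be a $3$--manifold whose boundary is a torus.
A \emph{slope} $r$ is an isotopy class of essential simple closed curves on $\partial M$.
We write $M(r)$ for the Dehn filling along $r$, and $\nc{r}$ for the normal closure in $\pi_1(M)$ of a curve of slope $r$.
Thus $\pi_1(M(r))=\pi_1(M)/\nc{r}$.
The core circle of the attached solid torus is called the \emph{core} of $M(r)$.
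The geometric intersection number of two slopes is denoted by $\Delta(r,s)$.

For the exterior of a non-trivial knot in $S^3$, the basic fact about the subgroups $\nc{r}$ is Property P, due to Kronheimer and Mrowka \cite{KM_P}: only the meridian normally generates the knot group.
Ito, Motegi and Teragaito deduced from it the \emph{peripheral Magnus property}, which says that $\nc{r}=\nc{s}$ only if $r=s$ \cite{IMT_Magnus}.
In \cite{IMT_I} they went on to study the sets
\[
\mathcal{S}_M(g)=\{\, r \mid g\in\nc{r} \,\},\qquad g\in\pi_1(M),
\]
and showed that for most hyperbolic knots every finite set of non-meridional slopes arises in this way.
See \cite{IMT_survey} for a survey.
This theory starts from Property P, so in order to carry it beyond $S^3$ one has to answer the following.

\begin{question}
\label{q_magnus}
Let $M$ be an irreducible $3$--manifold with torus boundary, other than a solid torus.
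When can two distinct slopes have the same normal closure?
\end{question}

If $\nc{r}=\nc{s}$ and $r\ne s$, then the core of $M(r)$ has finite order in $\pi_1(M(r))$.
So Question~\ref{q_magnus} is mainly a question about null-homotopic knots, and we turn to these.

Let $K$ be a null-homotopic knot in a closed $3$--manifold $Y$, with exterior $E(K)$ and group $G(K)=\pi_1(E(K))$.
We say that $K$ is \emph{trivial} if it bounds an embedded disk.
Let $\mu$ be a meridian and let $\lambda$ be the longitude which bounds a Seifert surface.
The curve $\mu^p\lambda^q$ has slope $p/q$, and $Y_{p/q}(K)$ denotes the corresponding filling of $E(K)$.
Since $K$ is null-homotopic, both $\mu$ and $\lambda$ lie in $\nc{\infty}$.
Therefore every slope $r$ gives an epimorphism
\[
\varphi_r\colon \pi_1(Y_r(K))=G(K)/\nc{r}\longrightarrow G(K)/\nc{\infty}=\pi_1(Y).
\]

\begin{question}
\label{q_boileau}
Let $K\subset Y$ be a non-trivial null-homotopic knot and let $r\neq\infty$.
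\begin{enumerate}
\item Can there be an orientation preserving homeomorphism $Y_r(K)\to Y$?
\item Can $\varphi_r$ be an isomorphism?
\end{enumerate}
\end{question}

For $Y=S^3$, the negative answers are the knot complement theorem of Gordon and Luecke \cite{GL_complement} and Property P, respectively.
Part (1) goes back to Boileau \cite[Problem~1.80(C)]{Kirby}; see also \cite{DL}.
It has been answered in the negative when $b_1(Y)>0$, by Lackenby \cite{Lackenby} using Gabai's sutured manifold theory, and when $Y$ is an L-space, by Gainullin \cite{Gainullin}.
The closest predecessor of this article is the work of Daemi and Lidman \cite{DL}.
They use instanton Floer homology to treat manifolds $Y$ whose $\SU$--representations satisfy a non-degeneracy condition.

The following well-known examples show that some exceptions are unavoidable in Question~\ref{q_magnus} and in Question~\ref{q_boileau}(2).

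\begin{example}[The sister of the figure-eight knot]
\label{sister}
Let $L_1\cup L_2$ be a Whitehead link.
The two surgeries of slope $\pm1$ on $L_2$ turn $L_1$ into a trefoil and a figure-eight knot.
Choose the link so that this trefoil is right-handed.
Let $Y$ be the lens space obtained by $5$--surgery on $L_1$, and let $K\subset Y$ be the image of $L_2$.
Then $K$ is null-homologous, hence null-homotopic.
It is non-trivial, because $5$--surgery on the figure-eight knot is not a lens space.
On the other hand, $5$--surgery on the right-handed trefoil is the lens space $-Y$ \cite{Moser}.
So $\varphi_r$ is an isomorphism for one of $r=\pm1$.
\end{example}

\begin{example}[The Klein bottle]
\label{klein}
Let $M$ be the orientable twisted $I$--bundle over the Klein bottle.
Then $\pi_1(M)=\langle x,y\mid xyx^{-1}=y^{-1}\rangle$, and $\pi_1(\partial M)=\langle x^2,y\rangle$.
For $k\ge1$ the elements $x^{2k}y$ and $x^{2k}y^{-1}$ represent distinct slopes, but they are conjugate.
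The two fillings are lens spaces of order $4k$.
\end{example}

\subsection{Results}
\label{results}

Our main result answers Question~\ref{q_boileau}(1), with no hypothesis on $Y$.

\begin{theorem}[Complement Theorem]
\label{complement}
Let $K$ be a non-trivial null-homotopic knot in a closed oriented $3$--manifold $Y$.
If $r\neq\infty$, then there is no orientation preserving homeomorphism between $Y_r(K)$ and $Y$.
\end{theorem}

Example~\ref{sister} shows that the orientation cannot be ignored.

\begin{corollary}
\label{determined}
Let $K_1$ and $K_2$ be knots in a closed oriented $3$--manifold $Y$, with $K_1$ null-homotopic.
If there is an orientation preserving homeomorphism $E(K_1)\to E(K_2)$, then there is an orientation preserving homeomorphism $(Y,K_1)\to(Y,K_2)$.
\end{corollary}

For Question~\ref{q_boileau}(2), lens spaces are the only source of trouble.

\begin{theorem}[Property P]
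\label{propertyP}
Let $Y$ be a closed oriented $3$--manifold without lens space summands, and let $K\subset Y$ be a non-trivial null-homotopic knot.
If $r\ne\infty$, then $\varphi_r$ is not injective.
Moreover $\pi_1(Y_r(K))$ and $\pi_1(Y)$ are not isomorphic, and neither are their profinite completions.
\end{theorem}

Returning to Question~\ref{q_magnus}, we obtain the following.

\begin{theorem}[Peripheral Magnus property]
\label{magnus}
Let $M$ be an irreducible $3$--manifold with torus boundary, other than a solid torus.
Suppose that $\nc{r}=\nc{s}$ for distinct slopes $r$ and $s$.
Then one of the following holds.
\begin{enumerate}
\item $\pi_1(M(r))$ is finite.
\item $\Delta(r,s)=1$, and $M(r)$ is a non-prime rational homology sphere which has a lens space summand.
\end{enumerate}
\end{theorem}

Examples~\ref{sister} and \ref{klein} belong to case (1).
We do not know whether case (2) occurs.

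Following \cite{IMT_I}, call $s$ a \emph{torsion slope} if $\pi_1(M(s))$ has a non-trivial element of finite order.
Away from the torsion slopes, the normal closures are ordered by inclusion just as for a knot in $S^3$, where the slope $s_0$ below is the meridian.

\begin{corollary}[Inclusions among normal closures]
\label{inclusion}
Let $M$ be as in Theorem~\ref{magnus}.
There is at most one non-torsion slope $s_0$ such that the core of $M(s_0)$ is null-homotopic.
For a non-torsion slope $s$ and a slope $r\ne s$, we have $\nc{r}\subset\nc{s}$ if and only if $s=s_0$.
In particular, if $\gamma$ is a curve of slope $r$, then $\mathcal{S}_M(\gamma)$ contains no non-torsion slope other than $r$ and $s_0$.
\end{corollary}

\subsection{Organization of the paper}
\label{organization}

Section~\ref{elementary} reduces the problem to surgeries of slope $1/n$ on knots with irreducible exterior.
Section~\ref{betti} recalls how a theorem of Gabai settles the case $b_1(Y)>0$.
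The rest of the argument concerns rational homology spheres.

We follow the strategy by which Kronheimer and Mrowka produce $\SU$--representations for surgeries on knots in $S^3$ \cite{KM_SU2}.
A representation of $G(K)$ determines a pair of angles $(\alpha,\beta)$, the holonomies of $\mu$ and $\lambda$.
Instanton Floer homology forces certain paths in the $(\alpha,\beta)$--plane to meet the set of such pairs.
If $\varphi_{1/n}$ is an isomorphism, then there is a natural path which meets this set only at the origin.
For $Y=S^3$ the path can be pushed off the origin.
In general it is not clear that this is possible: all representations of $\pi_1(Y)$ lie over the origin, and they may deform to representations of $G(K)$ in many directions.

The new point is that these directions are governed by a single element $\Lambda$ of the group ring $\Z[\pi_1(Y)]$, which records how the lifts of $K$ link in the universal cover of $Y$ (Definition~\ref{linking_element}).
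For a representation $\rho\colon\pi_1(Y)\to\SU$, the adjoint representation turns $\Lambda$ into a real symmetric $3\times3$ matrix $\Ad\rho(\Lambda)$.
In Section~\ref{signature} we use the signature theorem to control this matrix.

\begin{lemma}[Positivity Lemma]
\label{positivity}
Let $K$ be a null-homotopic knot in a closed oriented $3$--manifold $Y$, and let $n\ge1$.
Suppose that there is an orientation preserving homeomorphism $Y\to Y_{1/n}(K)$.
Then $I+n\Ad\rho(\Lambda)$ is positive definite for every representation $\rho\colon\pi_1(Y)\to\SU$.
\end{lemma}

In Section~\ref{representations} we show that positivity is what is needed to push the path off the origin.
No non-degeneracy is required.

\begin{lemma}[Representation Lemma]
\label{representation}
Let $K$ be a non-trivial null-homotopic knot with irreducible exterior in a rational homology sphere $Y$, and let $n\ge1$.
Suppose that $I+n\Ad\rho(\Lambda)$ is positive definite for every representation $\rho\colon\pi_1(Y)\to\SU$.
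Then there is a representation $G(K)\to\SU$ which kills $\mu\lambda^n$ but does not kill $\mu$.
\end{lemma}

The proof also uses Ni's theorem that null-homotopic knots have Property R \cite{Ni}.
Theorems~\ref{complement} and \ref{propertyP} are proved in Section~\ref{main}, and Theorem~\ref{magnus} in Section~\ref{same_closure}.

\section{Elementary properties of the epimorphisms $\varphi_r$}
\label{elementary}

Throughout this section $K$ is a null-homotopic knot in a closed $3$--manifold $Y$.
Intersection with a Seifert surface gives a splitting $H_1(E(K))=H_1(Y)\oplus\Z[\mu]$, in which $[\lambda]=0$.

\begin{proposition}
\label{hopf}
For a slope $r\ne\infty$ the following are equivalent.
\begin{enumerate}
\item $\nc{r}=\nc{\infty}$.
\item $\varphi_r$ is an isomorphism.
\item $\pi_1(Y_r(K))$ is isomorphic to $\pi_1(Y)$.
\item $\pi_1(Y_r(K))$ and $\pi_1(Y)$ have isomorphic profinite completions.
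\end{enumerate}
If they hold, then $r=1/n$ for an integer $n\ne0$, and the core of $Y_r(K)$ is null-homotopic.
\end{proposition}

\begin{proof}
Clearly (1)$\Leftrightarrow$(2)$\Rightarrow$(3)$\Rightarrow$(4).
Assume (4).
A topologically finitely generated profinite group is Hopfian, so the epimorphism of completions induced by $\varphi_r$ is injective.
The group $\pi_1(Y_r(K))$ is residually finite by \cite{Hempel} and geometrization.
Hence $\varphi_r$ is injective, which is (2).

Since $H_1(Y_{p/q}(K))=H_1(Y)\oplus\Z/p$, condition (3) forces $p=\pm1$.
By (1), the subgroup $\nc{r}$ contains $\mu$ and $\lambda$, so the core of $Y_r(K)$ is null-homotopic.
\end{proof}

\begin{proposition}
\label{reduction}
Suppose that $K$ is non-trivial.
Then $Y=Y^\circ\# Z$, where $K$ is a non-trivial null-homotopic knot in $Y^\circ$ whose exterior in $Y^\circ$ is irreducible and has incompressible boundary.
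Furthermore:
\begin{enumerate}
\item if $Y_r(K)$ and $Y$ are homeomorphic as oriented manifolds, then so are $Y^\circ_r(K)$ and $Y^\circ$;
\item if $\varphi_r$ is an isomorphism for $K\subset Y$, then it is an isomorphism for $K\subset Y^\circ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $E(K)=E^\circ\#Z$, where $E^\circ$ is the prime summand containing the boundary, and let $Y^\circ$ be the meridional filling of $E^\circ$.
Then $E^\circ$ is irreducible, and $Y_r(K)=Y^\circ_r(K)\#Z$ for every $r$.
Since $\pi_1(Y^\circ)$ is a free factor of $\pi_1(Y)$, the knot $K$ is null-homotopic in $Y^\circ$.
If $\partial E^\circ$ were compressible, then $E^\circ$ would be a solid torus and $K$ would generate $\pi_1(Y^\circ)$.
Then $Y^\circ=S^3$ and $K$ would be trivial.

Assertion (1) follows from the uniqueness of the oriented prime decomposition.
Assertion (2) holds because the map $\varphi_r$ for $Y$ is the free product of the map $\varphi_r$ for $Y^\circ$ and the identity of $\pi_1(Z)$.
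\end{proof}

Reversing the orientation of $Y$ changes the slope $1/n$ into $-1/n$.
So we will always be able to assume that $n\ge1$.

\section{Manifolds with positive first Betti number}
\label{betti}

The result of this section is essentially contained in \cite{Gabai,Lackenby}.
We include a proof of the form that we need.

An \emph{$I$--cobordism} between closed connected surfaces $T_0$ and $T_1$ is a $3$--manifold $V$ with $\partial V=T_0\sqcup T_1$ such that both maps $H_1(T_i)\to H_1(V)$ are injective.

\begin{theorem}[{Gabai \cite[Theorem~1.8]{Gabai}}]
\label{gabai}
Let $M$ be an irreducible $3$--manifold whose boundary is an incompressible torus.
Let $S\subset M$ be a closed Thurston norm minimizing surface with $[S]\ne0$ in $H_2(M)$.
Suppose that every $I$--cobordism in $M-S$ having $\partial M$ as a boundary component is a product.
Then for all slopes $s$, with at most one exception, $M(s)$ has a taut foliation transverse to the core.
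\end{theorem}

By Novikov's theorem, a closed transversal to a taut foliation has infinite order in the fundamental group.

\begin{proposition}
\label{one_core}
Let $M$ be an irreducible $3$--manifold whose boundary is an incompressible torus, and suppose that $H_2(M)\ne0$.
Then there is at most one slope $s$ for which the core of $M(s)$ has finite order in $\pi_1(M(s))$.
\end{proposition}

\begin{proof}
Choose a closed norm minimizing surface $S$ with $[S]\ne0$.
Let $V\subset M-S$ be an $I$--cobordism between $\partial M$ and a surface $T$, for instance a collar of $\partial M$.
The kernel of $H_1(\partial V;\Q)\to H_1(V;\Q)$ is half-dimensional, and it projects injectively to both $H_1(\partial M;\Q)$ and $H_1(T;\Q)$.
Hence $T$ is a torus, and the kernel is the graph of an isomorphism between these two spaces.
This gives a bijection $s\mapsto s_T$ from slopes on $\partial M$ to slopes on $T$.

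Let $M'$ be the closure of $M-V$.
It is irreducible, and it is not a solid torus because it contains $S$.
So $T$ is incompressible in $M'$, and it is incompressible in $V$ for homological reasons.
The union of two $I$--cobordisms along a common boundary torus is again an $I$--cobordism.
By Haken finiteness we may therefore choose $V$ so that $M'$ and $S$ satisfy the hypothesis of Theorem~\ref{gabai}.

Fix a slope $s$, and let $V(s)$ be the filling of $V$ along $s$.
Its core $c$ has infinite order in $H_1(V(s))$.
More precisely, $c$ is rationally homologous to a non-zero multiple of a curve on $T$ whose slope is not $s_T$.
We separate two cases.

\smallskip
\noindent\textbf{Case 1.} $T$ is incompressible in $V(s)$.
Then $\pi_1(V(s))$ injects into $\pi_1(M(s))$, so $c$ has infinite order in $\pi_1(M(s))$.

\smallskip
\noindent\textbf{Case 2.} $T$ is compressible in $V(s)$.
Then $V(s)$ is the connected sum of a solid torus with meridian $s_T$ and a closed manifold $Z$.
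Thus $M(s)=M'(s_T)\#Z$.
The projection $\pi_1(M(s))\to\pi_1(M'(s_T))$ sends $c$ to a conjugate of a non-zero power of the core of $M'(s_T)$.
By Theorem~\ref{gabai}, this has infinite order for all $s$ with at most one exception.
\end{proof}

\begin{corollary}
\label{QHS}
Let $K\subset Y$ be a non-trivial null-homotopic knot with irreducible exterior.
If $\varphi_r$ is an isomorphism for some $r\ne\infty$, then $Y$ is a rational homology sphere.
\end{corollary}

\begin{proof}
As in Proposition~\ref{reduction}, $\partial E(K)$ is incompressible.
By Proposition~\ref{hopf}, the cores of both fillings $Y$ and $Y_r(K)$ are null-homotopic.
So $H_2(E(K))=0$ by Proposition~\ref{one_core}.
Since $\chi(E(K))=0$, we have $b_1(Y)=b_1(E(K))-1=b_2(E(K))=0$.
\end{proof}

\section{Positivity Lemma}
\label{signature}

In this section $K$ is any null-homotopic knot in a closed $3$--manifold $Y$.
Put $\Pi=\pi_1(Y)$, and denote the image of $g\in G(K)$ in $\Pi$ by $\bar g$.

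\subsection{Linking in the universal cover}

Orient $K$ parallel to $\lambda$, so that $\mu$ links $K$ positively.
Take the base point on $\partial E(K)$.
Let $\widetilde Y$ be the universal cover of $Y$, fix a lift of the base point, and let $\widetilde K$ be the lift of $K$ next to it.
The preimage of $K$ is the disjoint union of the circles $h\widetilde K$ for $h\in\Pi$.
Since $H_1(\widetilde Y)=0$, disjoint closed curves in $\widetilde Y$ have a well-defined linking number, and it is symmetric.

An element $x\in\nc{\infty}$ lifts to a loop $\tilde x$ which is disjoint from the preimage of $K$.
Put
\[
\ell(x)=\sum_{h\in\Pi}\lk(\tilde x,h\widetilde K)\,h\ \in\ \Z[\Pi].
\]
The sum is finite, because $\tilde x$ bounds a compact $2$--chain.
The map $\ell$ is a homomorphism from $\nc{\infty}$ to the additive group $\Z[\Pi]$, and
\begin{equation}
\label{equivariance}
\ell(\mu)=1,\qquad \ell(gxg^{-1})=\bar g\,\ell(x)\quad\text{for } g\in G(K).
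\end{equation}

\begin{definition}
\label{linking_element}
The \emph{linking element} of $K$ is $\Lambda=\ell(\lambda)\in\Z[\Pi]$.
\end{definition}

Since $\lambda\in\nc{\infty}$, we can write
\begin{equation}
\label{word}
\lambda=\prod_{k=1}^{m} g_k\,\mu^{\epsilon_k}g_k^{-1},\qquad g_k\in G(K),\quad \epsilon_k=\pm1 .
\end{equation}
We fix such an expression from now on.
A representation of $\Pi$ will be extended linearly to $\Z[\Pi]$.

\begin{lemma}
\label{Lambda}
Let $A\colon\Pi\to\mathrm{O}(d)$ be an orthogonal representation.
\begin{enumerate}
\item $\Lambda=\sum_k\epsilon_k\bar g_k$, and $\sum_k\epsilon_k=0$.
\item The matrix $A(\Lambda)$ is symmetric.
\item If $\varphi_{1/n}$ is an isomorphism, then $I+nA(\Lambda)$ is invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply \eqref{equivariance} to \eqref{word} for the first equality, and abelianize \eqref{word} for the second.

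(2) For $h\neq1$, the coefficient of $h$ in $\Lambda$ is $\lk(\widetilde K,h\widetilde K)$.
This equals $\lk(\widetilde K,h^{-1}\widetilde K)$, which is the coefficient of $h^{-1}$.
Now use $A(h^{-1})=A(h)^{T}$.

(3) By hypothesis, $\mu$ is a product of conjugates of $(\mu\lambda^n)^{\pm1}$.
Applying $\ell$ gives $1=t\,(1+n\Lambda)$ for some $t\in\Z[\Pi]$.
\end{proof}

\subsection{The signature of the surgery cobordism}

Let $n\ge1$.
Take $n$ parallel copies $K_1,\dots,K_n$ of $K$ inside its tubular neighborhood, pushed off along $\lambda$.
Let $W$ be obtained from $Y\times[0,1]$ by attaching a $2$--handle with framing $+1$ along each $K_i\times\{1\}$.
The $n$ surgeries turn the neighborhood of $K$ into a solid torus with meridian $\mu\lambda^n$.
So $W$ is a cobordism from $Y$ to $Y_{1/n}(K)$.
The attaching circles are null-homotopic, hence $\pi_1(W)=\Pi$, and the inclusion of $Y_{1/n}(K)$ induces $\varphi_{1/n}$.

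For an orthogonal representation $A$ of $\Pi$, let $\sign_A(W)$ be the signature of the intersection form on $H_2(W;A)$.

\begin{lemma}
\label{twisted}
For $A\colon\Pi\to\mathrm{O}(d)$ we have
\[
\sign_A(W)=d(n-1)+\sign\big(I+nA(\Lambda)\big).
\]
In particular, the ordinary signature of $W$ is $n$.
\end{lemma}

\begin{proof}
The core of the $i$-th handle and a null-homotopy of $K_i$ in $Y$ form a sphere $\Sigma_i$ in $W$.
The exact sequence of the pair $(W,Y)$ gives $H_2(W;A)=H_2(Y;A)\oplus(\R^d)^n$, where the second summand is carried by these spheres.
The first summand comes from the boundary, so it lies in the radical of the form.

The universal cover of $W$ is obtained from $\widetilde Y\times[0,1]$ by attaching $2$--handles along all lifts of the $K_i$.
The intersection numbers of the lifted spheres are the linking numbers of the lifted framed circles.
So the $\Z[\Pi]$--valued intersection number of $\Sigma_i$ and $\Sigma_j$ is $\ell(\lambda)=\Lambda$ if $i\ne j$, and it is $\ell(\mu\lambda)=1+\Lambda$ if $i=j$.

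Thus the form on $\R^n\otimes\R^d$ is $I+J\otimes A(\Lambda)$, where $J$ is the $n\times n$ matrix all of whose entries are $1$.
The eigenvalues of $J$ are $0$, with multiplicity $n-1$, and $n$.
This gives the formula.
For the trivial representation, $A(\Lambda)=0$ by Lemma~\ref{Lambda}(1).
\end{proof}

We recall the invariant of Atiyah, Patodi and Singer.
Let $X$ be a closed oriented $3$--manifold and $A\colon\pi_1(X)\to\mathrm{O}(d)$ a representation.
Let $\eta(X,A)$ be the $\eta$--invariant of the odd signature operator twisted by $A\otimes\mathbb{C}$, minus $d$ times the untwisted one.

\begin{theorem}[{Atiyah--Patodi--Singer \cite[Theorem~2.4]{APS2}}]
\label{APS}
The number $\eta(X,A)$ depends only on the oriented diffeomorphism type of the pair $(X,A)$, and it changes sign with the orientation.
If $W$ is a compact oriented $4$--manifold and $A\colon\pi_1(W)\to\mathrm{O}(d)$ is a representation, then
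\[
\eta(\partial W,A)=d\cdot\sign(W)-\sign_A(W).
\]
\end{theorem}

For fixed $X$ and $d$, the function $A\mapsto\eta(X,A)$ is bounded.
Indeed, the space of representations is compact, so it suffices to see that the function is locally bounded.
Near a given representation the twisted operators form a continuous family.
After the finitely many eigenvalues in a small interval about $0$ are removed, the $\eta$--invariant of such a family varies continuously \cite[Section~2]{APS3}.

\subsection{Proof of the lemma}

We identify $\SU$ with the unit quaternions.
The adjoint representation $\Ad\colon\SU\to\mathrm{SO}(3)$ is the action by conjugation on the imaginary quaternions.

\begin{lemma_positivity}[Positivity Lemma]
Let $K$ be a null-homotopic knot in a closed oriented $3$--manifold $Y$, and let $n\ge1$.
Suppose that there is an orientation preserving homeomorphism $Y\to Y_{1/n}(K)$.
Then $I+n\Ad\rho(\Lambda)$ is positive definite for every representation $\rho\colon\pi_1(Y)\to\SU$.
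\end{lemma_positivity}

\begin{proof}
Let $f\colon Y\to Y_{1/n}(K)$ be an orientation preserving diffeomorphism respecting base points.
By Proposition~\ref{hopf}, $\varphi_{1/n}$ is an isomorphism.
So $\theta=\varphi_{1/n}\circ f_*$ is an automorphism of $\Pi$.

Let $R=\Hom(\Pi,\SU)$, and for $\rho\in R$ put
\[
D(\rho)=3-\sign\big(I+n\Ad\rho(\Lambda)\big)\ \ge\ 0 .
\]
We have to show that $D(\rho)=0$.

\begin{claim}
\label{periodic}
There is an integer $N\ge1$ such that $D(\rho\circ\theta^{N})=D(\rho)$ for all $\rho\in R$.
\end{claim}

\begin{proof}
By Lemma~\ref{Lambda}, the symmetric matrix $I+n\Ad\rho(\Lambda)$ is invertible for every $\rho$.
So $D$ is constant on each connected component of $R$.
The real algebraic set $R$ has finitely many components, and they are permuted by the homeomorphism $\rho\mapsto\rho\circ\theta$.
Let $N$ be the order of this permutation.
\end{proof}

Write $e(\rho)=\eta(Y,\Ad\rho)$.
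The diffeomorphism $f$ shows that
\[
\eta\big(Y_{1/n}(K),\,\Ad\rho\circ\varphi_{1/n}\big)=e(\rho\circ\theta).
\]
Apply Theorem~\ref{APS} to the cobordism $W$, whose boundary is $Y_{1/n}(K)\sqcup-Y$.
Together with Lemma~\ref{twisted}, it gives
\[
e(\rho\circ\theta)-e(\rho)=3n-\Big(3(n-1)+\sign\big(I+n\Ad\rho(\Lambda)\big)\Big)=D(\rho).
\]
Replace $\rho$ by $\rho\circ\theta^j$ and sum over $0\le j<kN$.
Since $D\ge0$, Claim~\ref{periodic} gives
\[
e(\rho\circ\theta^{kN})-e(\rho)=\sum_{j=0}^{kN-1}D(\rho\circ\theta^j)\ \ge\ k\,D(\rho)
\]
for every $k\ge1$.
The left-hand side is bounded independently of $k$.
Hence $D(\rho)=0$.
\end{proof}

\begin{remark}
The opposite sign convention in Theorem~\ref{APS} replaces $e$ by $-e$ and does not affect the argument.
On the other hand, it is essential that $f$ preserves orientation.
The conclusion of the lemma fails for the knot in Example~\ref{sister}, as Lemma~\ref{representation} shows.
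\end{remark}

\section{Representation Lemma}
\label{representations}

In this section $K$ is a non-trivial null-homotopic knot with irreducible exterior in a rational homology sphere $Y$.
Define
\[
\mathcal{X}=\big\{(\alpha,\beta)\in\R^2 \ \big|\ \rho(\mu)=e^{\alpha\ii}\text{ and }\rho(\lambda)=e^{\beta\ii}\text{ for some }\rho\colon G(K)\to\SU\big\}.
\]
This set is closed, because $\Hom(G(K),\SU)$ is compact.
It is invariant under translation by $2\pi\Z^2$ and under $(\alpha,\beta)\mapsto(-\alpha,-\beta)$.

\subsection{Instanton homology of the zero surgery}

Let $X$ be a closed oriented $3$--manifold and let $w$ be a $1$--cycle in $X$.
The pair $(X,w)$ is \emph{admissible} if $w$ has odd intersection number with some closed oriented surface.
In that case Floer's instanton homology $I_*(X)_w$ is defined \cite{BD,Donaldson}.
The framed instanton homology $I^{\#}(X,w)$ is defined for every pair, and up to isomorphism it depends only on the class of $w$ in $H_1(X;\Z/2)$; see \cite{Scaduto}.
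We use complex coefficients.
We need the following results.

\begin{theorem}[{Ni \cite{Ni}}]
\label{ni}
Let $K$ be a non-trivial null-homotopic knot in a closed oriented $3$--manifold $Y$.
If $Y-K$ has no $S^1\times S^2$ summand, then neither has $Y_0(K)$.
\end{theorem}

\begin{theorem}[{Kronheimer--Mrowka \cite[Theorem~7.21]{KM_sutures}}]
\label{nonvanishing}
If $X$ is irreducible and $(X,w)$ is admissible, then $I_*(X)_w\ne0$.
\end{theorem}

\begin{theorem}[{see Scaduto \cite{Scaduto}}]
\label{framed}
\
\begin{enumerate}
\item If $(X,w)$ is admissible, then $I^\#(X,w)\ne0$ if and only if $I_*(X)_w\ne0$.
\item If $X$ is a rational homology sphere, then $I^\#(X,w)$ has Euler characteristic $|H_1(X)|$.
\item $I^\#(X_1\#X_2,w_1+w_2)\cong I^\#(X_1,w_1)\otimes I^\#(X_2,w_2)$.
\end{enumerate}
\end{theorem}

For (1), recall that $I^\#(X,w)$ is computed from the kernel of the operator $u^2-64$ on $I_*(X)_w$ \cite[Theorem~1.3]{Scaduto}, and that this operator is nilpotent \cite{Froyshov}.

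The next proposition is the holonomy perturbation argument of \cite{KM_SU2}, applied in $Y$.
For similar uses outside $S^3$, see \cite{LPZ,GSZ}.

\begin{proposition}
\label{graphs}
Let $f\colon\R\to\R$ be a smooth, odd, $2\pi$--periodic function.
Then $\mathcal{X}$ contains a point $(\alpha,f(\alpha)-\pi)$ with $0\le\alpha\le\pi$.
\end{proposition}

\begin{proof}
Put $X=Y_0(K)$, and let $w$ be the core of the filling solid torus $V$.
We first show that $I_*(X)_w\ne0$.
The group $H_2(X)\cong\Z$ is generated by a capped-off Seifert surface, which meets $w$ once.
By Theorem~\ref{ni} we can write $X=X_1\#X_2$, where $X_1$ is irreducible with $b_1(X_1)=1$, and $X_2$ is a rational homology sphere, possibly $S^3$.
The cycle $w$ is homologous to $w_1+w_2$ with $w_i\subset X_i$, and $(X_1,w_1)$ is admissible.
Theorems~\ref{nonvanishing} and \ref{framed} give
\[
I^\#(X,w)\cong I^\#(X_1,w_1)\otimes I^\#(X_2,w_2)\ne0 .
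\]
Hence $I_*(X)_w\ne0$.

The critical points of the Chern--Simons functional for $(X,w)$ are the conjugacy classes of representations $\rho\colon G(K)\to\SU$ with $\rho(\lambda)=-1$.
The meridian of $V$ is $\lambda$, and $\mu$ is a longitude of $V$.
A class function on $\SU$ corresponds to an even $2\pi$--periodic function $g$, and it defines a holonomy perturbation supported in $V$.
By the computation of Braam and Donaldson \cite{BD}, as used in \cite{KM_SU2}, the critical points of the perturbed functional are the conjugacy classes of representations $\rho\colon G(K)\to\SU$ with
\[
\rho(\mu)=e^{\alpha\ii},\qquad \rho(\lambda)=-e^{-g'(\alpha)\ii}\qquad\text{for some }\alpha .
\]
Take $g$ with $g'=-f$.
Instanton homology does not depend on the holonomy perturbation, and it is non-zero, so there is a critical point.
This gives a point $(\alpha,f(\alpha)-\pi)$ of $\mathcal{X}$.
By the symmetries of $\mathcal{X}$ and $f$, we may take $0\le\alpha\le\pi$.
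\end{proof}

\subsection{The set $\mathcal{X}$ near the origin}

\begin{lemma}
\label{walls}
If $(\alpha,\beta)\in\mathcal{X}$ and $\alpha\in\pi\Z$, then $\beta\in2\pi\Z$.
\end{lemma}

\begin{proof}
If $\rho(\mu)=\pm1$, then $\rho(\lambda)=(\pm1)^{\sum_k\epsilon_k}=1$ by \eqref{word} and Lemma~\ref{Lambda}(1).
\end{proof}

\begin{lemma}
\label{corner}
Suppose that $I+n\Ad\rho(\Lambda)$ is positive definite for every $\rho\colon\pi_1(Y)\to\SU$.
Then there is $\varepsilon$ with $0<\varepsilon<\pi$ such that
\[
(\alpha,\beta)\in\mathcal{X},\quad 0<\alpha\le\varepsilon,\quad|\beta|\le\varepsilon
\qquad\Longrightarrow\qquad \alpha+n\beta>0 .
\]
\end{lemma}

\begin{proof}
If not, there are representations $\rho_j\colon G(K)\to\SU$ with $\rho_j(\mu)=e^{\alpha_j\ii}$ and $\rho_j(\lambda)=e^{\beta_j\ii}$, where
\[
\alpha_j>0,\qquad \alpha_j+n\beta_j\le0,\qquad(\alpha_j,\beta_j)\to(0,0).
\]
Pass to a subsequence so that $\rho_j$ converges.
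The limit kills $\mu$, so it defines a representation $\rho\colon\pi_1(Y)\to\SU$.

Apply $\rho_j$ to \eqref{word}.
The number of factors is independent of $j$, so
\[
e^{\beta_j\ii}
=\prod_{k=1}^m\exp\big(\epsilon_k\alpha_j\Ad\rho_j(g_k)\,\ii\big)
=1+\alpha_j\sum_{k=1}^m\epsilon_k\Ad\rho_j(g_k)\,\ii+O(\alpha_j^2).
\]
By Lemma~\ref{Lambda}(1), the matrices $\sum_k\epsilon_k\Ad\rho_j(g_k)$ converge to $\Ad\rho(\Lambda)$.
Take the inner product with $\ii$ and divide by $\alpha_j$.
Since $\beta_j\to0$, we obtain
\[
\lim_{j\to\infty}\frac{\beta_j}{\alpha_j}=\lim_{j\to\infty}\frac{\sin\beta_j}{\alpha_j}=\big\langle\Ad\rho(\Lambda)\,\ii,\ \ii\big\rangle .
\]
Therefore
\[
\big\langle\big(I+n\Ad\rho(\Lambda)\big)\ii,\ \ii\big\rangle=\lim_{j\to\infty}\frac{\alpha_j+n\beta_j}{\alpha_j}\le0,
\]
contrary to the hypothesis.
\end{proof}

\subsection{Proof of the lemma}

\begin{lemma_representation}[Representation Lemma]
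Let $K$ be a non-trivial null-homotopic knot with irreducible exterior in a rational homology sphere $Y$, and let $n\ge1$.
Suppose that $I+n\Ad\rho(\Lambda)$ is positive definite for every representation $\rho\colon\pi_1(Y)\to\SU$.
Then there is a representation $G(K)\to\SU$ which kills $\mu\lambda^n$ but does not kill $\mu$.
\end{lemma_representation}

\begin{proof}
Take $\varepsilon$ as in Lemma~\ref{corner}.
Consider the polygonal path $C$ from $(0,-\pi)$ to $(\pi,-\pi)$ made of the four segments
\begin{align*}
C_1&=\{0\}\times[-\pi,-\varepsilon/n], &
C_2&=[0,\varepsilon]\times\{-\varepsilon/n\},\\
C_3&=\{(\alpha,-\alpha/n)\mid\varepsilon\le\alpha\le\pi\}, &
C_4&=\{\pi\}\times[-\pi,-\pi/n].
\end{align*}
The last segment is a single point when $n=1$.

\begin{claim}
\label{meets}
The path $C$ meets $\mathcal{X}$.
\end{claim}

\begin{proof}
Suppose not.
Since $C$ is compact and $\mathcal{X}$ is closed, some neighborhood $U$ of $C$ is disjoint from $\mathcal{X}$.
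The union $C_2\cup C_3$ is the graph of the function $F(\alpha)=\min(-\varepsilon/n,-\alpha/n)$ on $[0,\pi]$.
Let $F_1$ be a smooth function uniformly close to $F$.
Let $\chi\colon[0,\pi]\to[0,1]$ be a smooth function which vanishes near $0$ and $\pi$, and which equals $1$ outside a small neighborhood of these two points.
Then $f=\chi\cdot(F_1+\pi)$ extends to a smooth, odd, $2\pi$--periodic function.
If the approximation is close enough and the neighborhood is small enough, the graph of $f-\pi$ over $[0,\pi]$ lies in $U$.
This contradicts Proposition~\ref{graphs}.
\end{proof}

By Lemma~\ref{walls}, the segments $C_1$ and $C_4$ miss $\mathcal{X}$.
A point of $C_2-C_1$ satisfies $0<\alpha\le\varepsilon$, $|\beta|\le\varepsilon$ and $\alpha+n\beta\le0$, so it is not in $\mathcal{X}$ by Lemma~\ref{corner}.
Hence $\mathcal{X}$ contains a point $(\alpha,-\alpha/n)$ of $C_3$.
The corresponding representation sends $\mu\lambda^n$ to $1$, and it sends $\mu$ to $e^{\alpha\ii}\ne1$.
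\end{proof}

\section{Complement Theorem and Property P}
\label{main}

\begin{thm_complement}[Complement Theorem]
Let $K$ be a non-trivial null-homotopic knot in a closed oriented $3$--manifold $Y$.
If $r\neq\infty$, then there is no orientation preserving homeomorphism between $Y_r(K)$ and $Y$.
\end{thm_complement}

\begin{proof}
Suppose that there is one.
By Proposition~\ref{reduction} we may assume that $E(K)$ is irreducible.
By Proposition~\ref{hopf}, $r=1/n$ and $\nc{r}=\nc{\infty}$.
After reversing the orientation of $Y$ if necessary, we have $n\ge1$.
By Corollary~\ref{QHS}, $Y$ is a rational homology sphere.

Lemma~\ref{positivity} now verifies the hypothesis of Lemma~\ref{representation}.
So some representation of $G(K)$ kills $\mu\lambda^n$ but not $\mu$.
This contradicts $\mu\in\nc{r}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{determined}]
Let $h\colon E(K_1)\to E(K_2)$ be an orientation preserving homeomorphism.
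Let $r$ be the slope which $h$ sends to the meridian of $K_2$.
Then $h$ extends to an orientation preserving homeomorphism $Y_r(K_1)\to Y$ which takes the core to $K_2$.
If $K_1$ is non-trivial, then $r=\infty$ by Theorem~\ref{complement}, and we are done.
If $K_1$ is trivial, then $r$ is $\infty$ or $1/n$ by Proposition~\ref{hopf}.
Precomposing $h$ with a twist along a spanning disk of $K_1$, we can again arrange that $r=\infty$.
\end{proof}

To deduce Theorem~\ref{propertyP}, we pass from fundamental groups to oriented manifolds.
This step rests on the geometrization theorem; we refer to \cite[Sections~1.7 and 2.1]{AFW} for the facts that we use.

\begin{lemma}
\label{oriented}
Let $Y$ and $Y'$ be oriented rational homology spheres, and suppose that $Y$ has no lens space summand.
Let $\varphi\colon\pi_1(Y')\to\pi_1(Y)$ be an isomorphism with $\varphi_*[Y']=[Y]$ in $H_3(\pi_1(Y))$.
Then $Y'$ and $Y$ are homeomorphic as oriented manifolds.
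\end{lemma}

\begin{proof}
The prime summands $Y_i$ of $Y$ and $Y_i'$ of $Y'$ have non-trivial, freely indecomposable fundamental groups, none of which is infinite cyclic.
By the Kurosh subgroup theorem we can number them so that $\varphi$ maps $\pi_1(Y_i')$ onto a conjugate of $\pi_1(Y_i)$.
We have $H_3(\pi_1(Y))=\bigoplus_iH_3(\pi_1(Y_i))$, and inner automorphisms act trivially on homology.
So the resulting isomorphisms $\pi_1(Y_i')\to\pi_1(Y_i)$ also preserve fundamental classes.
Thus we may assume that $Y$ and $Y'$ are prime.

If $Y$ is aspherical, then $\varphi$ is induced by a homeomorphism.
It has degree one because $\varphi_*[Y']=[Y]$.

Otherwise $Y$ is spherical, and $\Gamma=\pi_1(Y)$ is not cyclic.
Such a manifold is determined by its fundamental group, so there is a homeomorphism $h\colon Y'\to Y$.
Suppose that $h$ reverses orientation.
Then the automorphism $\varphi\circ h_*^{-1}$ acts as $-1$ on $H_3(\Gamma)\cong\Z/|\Gamma|$.
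After composing with an inner automorphism, it preserves a Sylow $2$--subgroup $\Gamma_2$.
The group $H_3(\Gamma_2)\cong\Z/|\Gamma_2|$ maps isomorphically onto the $2$--primary part of $H_3(\Gamma)$.
By the classification of spherical groups, $\Gamma_2$ is either cyclic of order at least $4$ or generalized quaternion.
In both cases every automorphism of $\Gamma_2$ acts on $H_3(\Gamma_2)$ as multiplication by a square \cite{Swan}.
But $-1$ is not a square modulo $4$.
Hence $h$ preserves orientation.
\end{proof}

\begin{thm_P}[Property P]
Let $Y$ be a closed oriented $3$--manifold without lens space summands, and let $K\subset Y$ be a non-trivial null-homotopic knot.
If $r\ne\infty$, then $\varphi_r$ is not injective.
Moreover $\pi_1(Y_r(K))$ and $\pi_1(Y)$ are not isomorphic, and neither are their profinite completions.
\end{thm_P}

\begin{proof}
By Proposition~\ref{hopf}, it suffices to show that $\varphi_r$ is not an isomorphism.
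Suppose that it is.
As in the previous proof, we may assume that $E(K)$ is irreducible, that $r=1/n$ with $n\ge1$, and that $Y$ is a rational homology sphere.
The passage from $Y$ to $Y^\circ$ in Proposition~\ref{reduction} creates no lens space summand.

The cobordism $W$ of Section~\ref{signature} has fundamental group $\pi_1(Y)$.
It shows that $(\varphi_r)_*[Y_r(K)]=[Y]$ in $H_3(\pi_1(Y))$.
By Lemma~\ref{oriented}, $Y_r(K)$ and $Y$ are homeomorphic as oriented manifolds.
This contradicts Theorem~\ref{complement}.
\end{proof}

\section{Slopes $r,s$ with $\nc{r}=\nc{s}$}
\label{same_closure}

In this section $M$ is an irreducible $3$--manifold with torus boundary, other than a solid torus.
Its boundary is then incompressible.
In particular, the core of a filling of $M$ never bounds an embedded disk.

\begin{thm_magnus}[Peripheral Magnus property]
Suppose that $\nc{r}=\nc{s}$ for distinct slopes $r$ and $s$ on $\partial M$.
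Then one of the following holds.
\begin{enumerate}
\item $\pi_1(M(r))$ is finite.
\item $\Delta(r,s)=1$, and $M(r)$ is a non-prime rational homology sphere which has a lens space summand.
\end{enumerate}
\end{thm_magnus}

\begin{proof}
Put $Y=M(r)$, and let $K$ be its core.
Assume that $\Pi=\pi_1(Y)=\pi_1(M(s))$ is infinite.
The image of $\pi_1(\partial M)$ in $\Pi$ is generated by $K$, and both slopes lie in the kernel.
So the order of $K$ divides $\Delta(r,s)$.

Suppose first that $\Pi$ is torsion-free.
Then $K$ is null-homotopic, and $Y$ has no lens space summand.
The equality $\nc{r}=\nc{s}$ says that a non-trivial surgery on $K$ induces an isomorphism onto $\pi_1(Y)$.
This contradicts Theorem~\ref{propertyP}.

Hence $\Pi$ has torsion.
A closed prime $3$--manifold with infinite fundamental group is aspherical or $S^1\times S^2$, so its group is torsion-free.
Thus both $M(r)$ and $M(s)$ are non-prime.
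By a theorem of Gordon and Luecke \cite{GL_reducible}, two reducible fillings of an irreducible manifold are at distance at most one.
So $\Delta(r,s)=1$, and again $K$ is null-homotopic.
Now $Y$ is a rational homology sphere by Corollary~\ref{QHS}, and it has a lens space summand by Theorem~\ref{propertyP}.
\end{proof}

\begin{remark}
In case (2) the core is null-homotopic, so Theorem~\ref{complement} applies.
Thus, if $\nc{r}=\nc{s}$ with $r\ne s$ and the common quotient is infinite, then $M(r)$ and $M(s)$ are never homeomorphic as oriented manifolds.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{inclusion}]
The core of $M(s)$ is null-homotopic exactly when $\nc{s}$ is the normal closure of $\pi_1(\partial M)$.
Suppose that two distinct non-torsion slopes $s_0$ and $s_1$ have this property.
Then $\nc{s_0}=\nc{s_1}$, and $M(s_0)$ has no lens space summand.
This contradicts Theorem~\ref{propertyP}, applied to the core of $M(s_0)$.

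Now let $s$ be a non-torsion slope and let $r\ne s$.
If $\nc{r}\subset\nc{s}$, then the core of $M(s)$ has finite order, so it is null-homotopic and $s=s_0$.
Conversely, $\nc{s_0}$ contains $\pi_1(\partial M)$, and hence it contains $\nc{r}$.
The last assertion follows, since $s\in\mathcal{S}_M(\gamma)$ means that $\nc{r}\subset\nc{s}$.
\end{proof}

\end{document}
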